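\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm,mathrsfs,esint,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\np}{\nabla_{\Vert}}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\WB}{\mathrm{WB}}
\newcommand{\sC}{\mathscr{C}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}

\title{The regularity problem for coefficients that keep oscillating in the transversal direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
Let $L=\Div(A\nabla\cdot)$ be a real elliptic operator on the upper half space whose coefficients are merely measurable in the tangential variable $x$. The usual transversal conditions for the Dirichlet and regularity problems make $A(x,t)$ converge as $t\to0$. We show that the oscillation in $t$ need not decay at all, provided that the set of slices $A(\cdot,t)$ is not too large. For example, both problems are solvable for some exponent if $|\partial_tA|\le C/t$ and, for every $k$, the slices lie within $Ck^{-\alpha}$ of a $k$-dimensional subspace of $L^\infty$, where $\alpha>1/2$. The result fails for $\alpha=1/2$. It also fails if $t|\partial_tA|$ is allowed to grow, however slowly, even for $A=(1+a(x)b(t))I$. The main tool is a maximal form of the Kato square root estimate, which we obtain from Grothendieck's inequality.
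\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $\Omega:=\R^n\times(0,\infty)$ with $n\ge1$, and $L:=\Div(A\nabla\cdot)$. The $(n+1)\times(n+1)$ matrix $A$ is real, measurable and possibly nonsymmetric, and for some $\lambda\in(0,1)$ it satisfies
\begin{equation}\label{eq:ell}
A(x,t)\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |A(x,t)\xi|\le\lambda^{-1}|\xi|\qquad\text{for }\xi\in\R^{n+1}\text{ and a.e. }(x,t)\in\Omega.
\end{equation}
Our subject is the boundary value problem
\[\begin{cases}Lu=0&\text{in }\Omega,\\ u=f&\text{on }\partial\Omega,\end{cases}\]
with $f\in L^{p'}$ (the Dirichlet problem) or $\nabla f\in L^p$ (the regularity problem); see Definition \ref{def:bvp}.
\medskip

Ellipticity alone is not enough for either problem (cf. \cite{CFK81}, \cite{MM80}), and the theory has grown around two additional hypotheses. One is the Dahlberg--Kenig--Pipher (DKP) condition, a Carleson measure bound on $t|\nabla A|^2$ (cf. \cite{KP01} for the Dirichlet problem and \cite{DHP23}, \cite{MPT25} for the regularity problem). The other is $t$-independence, which permits arbitrary behavior in $x$. It was treated in \cite{JK81} and \cite{KP93} for symmetric matrices and, after the solution of the Kato problem \cite{AHLMT02}, in \cite{HKMP15a} and \cite{HKMP15b} in general. Recent extensions cover parabolic operators \cite{DPU25} and unbounded antisymmetric parts \cite{PPU26}.

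There are a few ways to relax $t$-independence without asking for regularity in $x$. One can allow a square Dini or Carleson perturbation (cf. \cite{FJK84}, \cite{FKP91}, \cite{KP95}, \cite{DFM23}). Ulmer solved the Dirichlet problem \cite{Ulm24} and the regularity problem \cite{Ulm25a} when $|\partial_tA|\le C/t$ and
\begin{equation}\label{eq:ulmer}
\int_0^\infty\Vert\partial_tA(\cdot,t)\Vert_{L^\infty}\,dt<\infty .
\end{equation}
In the plane he also solved the Dirichlet problem under an $L^1$ Carleson condition on $\partial_tA$ \cite{Ulm25b}. Each of these transversal conditions forces $A(x,t)$ to have a limit as $t\to0$ for a.e. $x$. The DKP condition does not, but it still makes $t\partial_tA$ small on most Whitney cubes.
\medskip

The introduction of \cite{Ulm25a} asks what other sufficient conditions there are. We give one of a different nature, in which the transversal oscillation does not have to decay. Think of
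\[t\mapsto A_t:=A(\cdot,t)\]
as a curve in $L^\infty(\R^n)$, whose points we call \emph{slices}. Condition \eqref{eq:ulmer} says that this curve has finite length. We restrict the set in which the curve moves, and let it move at unit speed in $\log t$ forever.

To be precise, we consider matrices of the form
\begin{equation}\label{eq:sep}
A(x,t)=\sum_{j\ge1}a_j(x)b_j(t),\qquad \sum_{j\ge1}|b_j(t)|^2\le1,\qquad \sum_{j>J}|a_j(x)|^2\le\varepsilon_0\quad\text{for some }J,
\end{equation}
where the $a_j$ are bounded measurable real matrices and the $b_j$ are real Borel functions. There is no restriction on $J$ or on the size of $a_1,\dots,a_J$. The last inequality is automatic if the sum is finite, or if $\sum|a_j|^2$ converges uniformly. Of the $\ell^2$-valued function $b=(b_j)$ we only require a scale invariant Dini condition in the mean:
\begin{equation}\label{eq:dini}
\sum_{m\ge0}\mu_m<\infty,\qquad \mu_m:=\sup_{r>0}\ \sup_{0<h\le2^{-m}r}\Big(\fint_r^{2r}|b(t+h)-b(t)|^2dt\Big)^{1/2}.
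\end{equation}
This holds if $|b'(t)|\le C/t$, and also if $b$ is constant on each interval $[2^k,2^{k+1})$. Our main result is the following.

\begin{thm}\label{MAINTHM}
There is $\varepsilon_0=\varepsilon_0(n,\lambda)>0$ with the following property. If $A$ satisfies \eqref{eq:ell}, \eqref{eq:sep} and \eqref{eq:dini}, then the elliptic measures of $L$ and $L^*$ belong to $A_\infty$, and there is $p>1$ such that $(D)_{p'}$ and $(R)_p$ hold for both operators.
\end{thm}

To our knowledge this is new already for $A=a_1(x)+a_2(x)\sin(\log t)$, even with scalar coefficients in the plane. It applies to any finite collection of $t$-independent elliptic matrices that are stacked in the layers $2^k\le t<2^{k+1}$ in an arbitrary order.

A condition that does not refer to a representation of $A$ can be given in terms of the Kolmogorov widths of the set of slices,
\[w_k(A):=\inf_{\dim E\le k}\ \sup_{t>0}\ \operatorname{dist}_{L^\infty}(A_t,E),\]
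where $E$ runs over the linear spaces of bounded real matrix functions on $\R^n$.

\begin{cor}\label{cor:width}
Let $A$ satisfy \eqref{eq:ell}. Assume that $|\partial_tA|\le C/t$, or merely that the variation of $t\mapsto A_t\in L^\infty$ over $[r,2r]$ is bounded independently of $r$. If $w_k(A)=O(k^{-\alpha})$ for some $\alpha>1/2$, then the conclusions of Theorem \ref{MAINTHM} hold.
\end{cor}

The widths see neither the order in which the slices occur nor how often they return. Here are three special cases.
\begin{itemize}
\item A curve of finite length has $w_k=O(1/k)$. Hence \eqref{eq:ulmer} is sufficient by itself, which contains the main theorem of \cite{Ulm25a}.
\item For the same reason it suffices that $|\partial_tA|\le C/t$ and $A(x,2t)=A(x,t)$. Independence of $t$ means invariance under all dilations of $t$, and we see that one dilation is enough.
\item Let $A(x,t)=a(x,\gamma(t))$, where $a(x,\cdot)$ is bounded in $C^s([0,1]^m)$ uniformly in $x$, and $s>m/2$. Approximation by piecewise polynomials gives $w_k=O(k^{-s/m})$. Thus every path $\gamma$ with $|\gamma'|\le C/t$ is allowed.
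\end{itemize}

Both hypotheses of the corollary are sharp.

\begin{thm}\label{thm:sharp}
Let $n=1$.
\begin{enumerate}[(i)]
\item Let $\eta:(0,1)\to(0,\infty)$ tend to $\infty$ as $t\to0$. There are a measurable $a:\R\to\{-1,1\}$ and a smooth $b:(0,\infty)\to[-\frac12,\frac12]$, with $b=0$ on $[1,\infty)$ and $|b'(t)|\le\eta(t)/t$ on $(0,1)$, such that the elliptic measure for $A=(1+a(x)b(t))I$ is not in $A_\infty$.
\item There is a symmetric elliptic $A$ with $|\partial_tA|\le C/t$ and $w_k(A)=O(k^{-1/2})$ whose elliptic measure is not in $A_\infty$.
\end{enumerate}
\end{thm}

Part (ii) is a variant of the classical examples in \cite{CFK81} and \cite{FJK84}. Part (i) has another source, namely the interaction of oscillations in $x$ and $t$ far below the Whitney scale. We point out that Theorem \ref{MAINTHM} is not a characterization, and does not aim to include conditions that are local in $x$, like the DKP condition. It has no analogue for the Neumann problem when $n\ge2$, since that problem can fail for all $p$ already for $t$-independent matrices \cite{Mou26}.
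\medskip

In the proof we cannot compare $L$ with a $t$-independent operator. Instead we show that $L$ behaves, up to Carleson errors, like an operator that depends \emph{only} on $t$. We use the language of homogenization, with correctors, flux correctors and laminates (cf. \cite{All02}). For one slice, the Kato estimate for systems says that the homogenization errors at the various scales satisfy a Carleson condition. The key step is that this remains true after taking the pointwise supremum over all slices. For that we expand the errors in power series with respect to the coefficients and apply Grothendieck's inequality. Such expansions are classical in the Kato problem, and they are used to estimate widths in \cite{CD16}.

The last part of the argument follows known lines. The integration by parts against a substitute for $t$ is in the spirit of \cite{KP01} and \cite{HKMP15a}. The duality argument for the regularity problem is due to \cite{KP95} and is also used in \cite{DHP23}, \cite{Fen23} and \cite{Ulm25a}.

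Sections \ref{sec:one} and \ref{sec:all} contain the Carleson bounds, and in Section \ref{sec:approx} we turn them into approximate solutions. Theorem \ref{MAINTHM} and its corollary are proved in Section \ref{sec:main}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

\section{Preliminaries}

\subsection{Notation and Setting}

We put $d:=n+1$ and write $e_1,\dots,e_d$ for the standard basis, so that $e_d$ is the $t$-direction. We also use the following notation.
\begin{itemize}
\item $\np:=(\partial_1,\dots,\partial_n,0)$ and $\Div_\Vert:=\np\cdot$. For a matrix field, $(\Div\Sigma)_i:=\sum_l\partial_l\Sigma_{il}$. If $\Sigma$ is antisymmetric, then $\Div\Sigma$ is divergence free.
\item $r_k:=2^k$ and $I_k:=[r_k,r_{k+1})$ for $k\in\mathbb Z$, and $k(t)$ is the index with $t\in I_{k(t)}$.
\item For a cube $Q\subset\R^n$ of side length $\ell(Q)$, $T(Q):=Q\times(0,\ell(Q))$. A Whitney cube is a set $W=Q_W\times I_k$ with $Q_W$ dyadic of side length $r_k$, and $W^*:=\frac32W$.
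\item $\Gamma(x):=\{(y,t):|x-y|<2\sqrt n\,t\}$, and $M$ is the Hardy--Littlewood maximal operator.
\item $N(F)(x):=\sup_{\Gamma(x)}|F|$ and $\tilde N(F)(x):=\sup_{(y,t)\in\Gamma(x)}\big(\fint_{B((y,t),t/2)}|F|^2\big)^{1/2}$.
\item $\dot W^{1,2}_0$ is the space of $w$ with $\nabla w,\,w/t\in L^2(\Omega)$. By Hardy's inequality it is the completion of $C_c^\infty(\Omega)$ under $\Vert\nabla w\Vert_2$.
\item $\varphi\in C_c^\infty(\R^n)$ is a fixed radial function with $\varphi\ge0$ and $\int\varphi=1$.
\end{itemize}
The area function and the Carleson function are
\[\mathcal A(F)(x):=\Big(\int_{\Gamma(x)}|F|^2\frac{dydt}{t^{n+1}}\Big)^{1/2},\qquad \mathcal C(F)(x):=\sup_{Q\ni x}\Big(\frac1{|Q|}\int_{T(Q)}|F|^2\frac{dydt}t\Big)^{1/2}.\]
From \cite{CMS85} we recall that
\begin{equation}\label{eq:tent}
\int_\Omega\frac{|F||F'|}{t}\lesssim\int_{\R^n}\mathcal A(F)\,\mathcal C(F'),\qquad \int_\Omega|F||F'|\lesssim\int_{\R^n}N(F)(x)\Big(\sup_{Q\ni x}\frac1{|Q|}\int_{T(Q)}|F'|\Big)dx .
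\end{equation}
We write $F\in\CM$ if $\Vert F\Vert_{\CM}:=\Vert\mathcal C(F)\Vert_\infty<\infty$, and $F\in\WB$ if $\sup_W\fint_W|F|^2<\infty$. Then $\CM\subset\WB$, and both classes are preserved by bounded multipliers. We abbreviate $F-F'\in\CM$ by
\[F\equiv F'.\]

\begin{defin}\label{def:bvp}
For $f\in C_c(\R^n)$ let $u(X)=\int f\,d\omega^X$, where $\omega$ is the elliptic measure of $L$. We say that $(D)_p$ holds if $\Vert N(u)\Vert_p\lesssim\Vert f\Vert_p$ for all such $f$. We say that $(R)_p$ holds if $\Vert\tilde N(\nabla u)\Vert_p\lesssim\Vert\nabla f\Vert_p$ for all such $f$ with $\nabla f\in L^p$.
\end{defin}

For smooth $f$ this $u$ is the Lax--Milgram solution. We freely use the interior and boundary De Giorgi--Nash--Moser theory (cf. \cite{Ken94}).

\subsection{Carleson sequences}

Let $\sC$ be the Banach space of sequences $g=(g_k)_{k\in\mathbb Z}$ of scalar or vector valued functions on $\R^n$ with
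\[\Vert g\Vert_\sC^2:=\sup_Q\frac1{|Q|}\sum_{r_k\le\ell(Q)}\int_Q|g_k|^2<\infty .\]
For a kernel $K$ we set $K_k:=r_k^{-n}K(\cdot/r_k)$.

\begin{lemma}\label{lem:seq}
Let $g\in\sC$.
\begin{enumerate}[(i)]
\item $\Vert(g_{k-m})_k\Vert_\sC\le\Vert g\Vert_\sC$ for $m\ge0$, and $\Vert(g_{k+1})_k\Vert_\sC\lesssim\Vert g\Vert_\sC$.
\item If $\int|K(y)|(1+|y|)^ndy<\infty$, then $(|K_k|*|g_k|^2)^{1/2}$ and $K_k*g_k$ have norm at most $C_K\Vert g\Vert_\sC$ in $\sC$.
\item If $\sup_k\fint_{I_k}|\beta(t)|^2dt\le B^2$, then $\Vert\beta(t)g_{k(t)}(x)\Vert_{\CM}\le B\Vert g\Vert_\sC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (iii) follow from the definitions. For (ii), integrate
\[\sum_{r_k\le\ell(Q)}\int_Q|g_k(x-r_ky)|^2dx\le(1+2|y|)^n|Q|\,\Vert g\Vert_\sC^2\]
against $|K(y)|dy$ and use the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Three known results}

The first is the solution of the Kato problem for systems, in its equivalent form as a quadratic estimate.

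\begin{prop}[\cite{AHMT01}, see also \cite{AKM06}]\label{prop:kato}
Let $\mathbf a$ be a measurable function on $\R^n$ whose values are linear maps of $\mathbb C^{n\times m}$, with $\operatorname{Re}\mathbf a\xi\cdot\bar\xi\ge\kappa|\xi|^2$ and $|\mathbf a|\le\kappa^{-1}$. Let $\mathbf L=-\Div(\mathbf a\nabla\cdot)$. Then
\[\int_0^\infty\Vert r(1+r^2\mathbf L)^{-1}\Div F\Vert_2^2\frac{dr}r\le C(n,m,\kappa)\Vert F\Vert_2^2\qquad\text{for }F\in L^2(\R^n;\mathbb C^{n\times m}).\]
\end{prop}

\begin{prop}[\cite{KKPT16}]\label{prop:cme}
Assume \eqref{eq:ell}. If $\Vert t\nabla u\Vert_{\CM}\lesssim\Vert u\Vert_\infty$ for all bounded solutions of $Lu=0$, then $\omega\in A_\infty$, and hence $(D)_q$ holds for all sufficiently large $q<\infty$.
\end{prop}

The third is Grothendieck's inequality (cf. \cite{Pis12}). In its dual form it says that, for a finite subset $\mathcal N$ of the unit ball of $\R^m$, the matrix $(u\cdot z)_{u,z\in\mathcal N}$ equals $K_G$ times a convex combination of rank one matrices with entries $\pm1$. Here $K_G$ is an absolute constant. We use it in the following way.

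\begin{prop}\label{prop:groth}
For every $m$ there are Borel functions $\alpha_i,\beta_i$ on the closed unit ball of $\R^m$ with values $\pm1$, and numbers $c_i\ge0$ with $\sum_ic_i\le4K_G$, such that $u\cdot z=\sum_ic_i\alpha_i(u)\beta_i(z)$ for all $u,z$ in the ball.
\end{prop}

\begin{proof}
Let $\mathcal N$ be a finite $\frac12$-net of the ball. By successive approximation, $u=\sum_{i\ge0}2^{-i}\pi_i(u)$ with Borel maps $\pi_i$ into $\mathcal N$. Expand $z$ in the same way, and apply the finite statement to each product $\pi_i(u)\cdot\pi_l(z)$.
\end{proof}

\section{Carleson bounds for a single slice}\label{sec:one}

\begin{lemma}\label{lem:system}
Let $\mathbf a$ be as in Proposition \ref{prop:kato} and let $F\in L^\infty$. For each $k$ the system
\[u_k=r_k^2\Div(\mathbf a\nabla u_k+F)\qquad\text{in }\R^n\]
has exactly one solution with $u_k,\nabla u_k$ uniformly locally in $L^2$. It depends holomorphically on $(\mathbf a,F)$ as an element of $W^{1,2}_{loc}$, and
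\begin{enumerate}[(i)]
\item $\fint_Q\big(|u_k/r_k|^2+|\nabla u_k|^2\big)\lesssim\Vert F\Vert_\infty^2$ whenever $\ell(Q)=r_k$;
\item $\Vert(u_k/r_k)_k\Vert_\sC+\Vert(\nabla u_k-\nabla u_{k-1})_k\Vert_\sC\lesssim\Vert F\Vert_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a cube $Q$ put $\varrho=\exp(-c\operatorname{dist}(\cdot,Q)/r_k)$. If $c$ is small, the form
\[(u,w)\mapsto\int r_k^{-2}u\cdot\bar w\varrho+\mathbf a\nabla u\cdot\nabla(\bar w\varrho)\]
is coercive on $W^{1,2}(\varrho\,dx)$, and this space does not depend on $Q$. The Lax--Milgram lemma gives existence, uniqueness and holomorphic dependence in this space, together with
\begin{equation}\label{eq:offdiag}
\int_Q|u_k/r_k|^2+|\nabla u_k|^2\lesssim\int|F|^2\varrho .
\end{equation}
This proves (i).

For (ii) assume $\Vert F\Vert_\infty=1$, fix $Q$, and split $F=F1_{3Q}+F1_{\R^n\setminus3Q}$. If $r_k\le\ell(Q)$, then by \eqref{eq:offdiag} the second part contributes at most $C|Q|r_k/\ell(Q)$ to $\int_Q|u_k/r_k|^2$, which is summable in $k$. For $r\in I_k$ the operator $(1+r^2\mathbf L)(1+r_k^2\mathbf L)^{-1}$ is uniformly bounded on $L^2$. Hence Proposition \ref{prop:kato} gives
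\[\sum_k\Vert r_k(1+r_k^2\mathbf L)^{-1}\Div(F1_{3Q})\Vert_2^2\lesssim|Q|,\]
and the bound for $u_k/r_k$ follows. Finally,
\[\Div\big(\mathbf a\nabla(u_k-u_{k-1})\big)=r_k^{-2}u_k-r_{k-1}^{-2}u_{k-1}.\]
So for $r_k\le\ell(Q)$ Caccioppoli's inequality bounds $\int_Q|\nabla(u_k-u_{k-1})|^2$ by $C\int_{3Q}(|u_k/r_k|^2+|u_{k-1}/r_{k-1}|^2)$.
\end{proof}

Let $X:=L^\infty(\R^n;\mathbb C^{d\times d})$. Let $\mathcal E\subset X$ be the convex set of real matrices that satisfy \eqref{eq:ell}, and let $\mathcal U:=\{a\in X:\operatorname{dist}(a,\mathcal E)<\lambda/2\}$. The matrices in $\mathcal U$ are uniformly bounded and accretive.

\begin{defin}\label{def:adm}
A family $g[a]=(g_k[a])_k$, $a\in\mathcal U$, is \emph{admissible} if $g:\mathcal U\to\sC$ is bounded and holomorphic. A family $u_k[a]\in W^{1,2}_{loc}(\R^n)$, real for $a\in\mathcal E$, is a \emph{potential} if $u_k/r_k$ and $\nabla(u_k-u_{k-1})$ are admissible and $\fint_Q|\nabla u_k|^2\lesssim1$ for $\ell(Q)=r_k$, uniformly in $k$ and $a$.
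\end{defin}

If $g$ is bounded in $\sC$, it is enough to check that each $g_k$ is holomorphic with values in $L^2_{loc}$. Indeed, by Minkowski's inequality the Cauchy integrals then obey the usual bounds in $\sC$, so that the Taylor series converge in $\sC$.
\medskip

For $a\in\mathcal U$ and $1\le j\le d$ we define the corrector $\phi_k^j$ and the flux $q_k^j$ by
\begin{equation}\label{eq:corr}
\phi_k^j=r_k^2\Div_\Vert q_k^j,\qquad q_k^j:=a(e_j+\np\phi_k^j).
\end{equation}
This is a scalar equation of the type in Lemma \ref{lem:system}. Let $R_k:=(1-r_k^2\Delta)^{-1}$ on $\R^n$. It is the convolution with $B_k$, where the Bessel kernel $B$ is positive and has integral one, and $B$ and $\nabla B$ are integrable and decay exponentially. We set
\[v_k^j:=r_k^2R_kq_k^j,\qquad (\sigma_k^j)_{il}:=\partial_i(v_k^j)_l-\partial_l(v_k^j)_i,\qquad \bar a_ke_j:=\varphi_k*R_kq_k^j ,\]
where $1\le i,l\le d$ and $\partial_d=0$ on functions of $x$. The matrix $\bar a_k$ plays the role of the homogenized matrix at scale $r_k$.

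\begin{prop}\label{prop:slice}
The following statements hold with constants depending only on $n$ and $\lambda$.
\begin{enumerate}[(i)]
\item The family $\phi^j$ and the entries of $\sigma^j$ are potentials.
\item The families $q_k^j-\bar a_ke_j-\Div_\Vert\sigma_k^j$, $r_k\nabla\bar a_k$ and $\bar a_k-\bar a_{k-1}$ are admissible.
\item $|\bar a_k|+r_k|\nabla\bar a_k|\lesssim1$, and $\Vert\bar a_k[a]-\bar a_k[a']\Vert_\infty\lesssim\Vert a-a'\Vert_\infty$ for $a,a'\in\mathcal E$.
\item For $a\in\mathcal E$ we have $(\lambda-(\bar a_k)_{dd})_+\lesssim(K_k*|\phi^d_k/r_k|^2)^{1/2}$, where $K:=|\nabla(\varphi*B)|$.
\end{enumerate}
\end{prop}

\begin{proof}
All these objects are holomorphic in $a$ with values in $L^2_{loc}$. This follows from Lemma \ref{lem:system}, whose uniformly local bounds allow us to pass holomorphy through the convolutions. So only the estimates need proof.

(i) Fix $i\le n$ and $j,l\le d$. The function $\psi=\epsilon\,\partial_i(v_k^j)_l$ is the only tempered solution of
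\[\psi=r_k^2\Div_\Vert\Big(\np\psi+\epsilon\Big(a_{lj}+\sum_{m\le n}a_{lm}\partial_m\phi_k^j\Big)e_i\Big).\]
Together with \eqref{eq:corr}, this is a triangular system for $(\phi_k^j,\psi)$ of the form in Lemma \ref{lem:system}, with $\mathbf a$ and $F$ independent of $k$. It is accretive if $\epsilon=\epsilon(\lambda)$ is small. Hence $\phi^j$ and all first derivatives of $v^j$ are potentials.

(ii) We have $-\Delta v_k^j=q_k^j-R_kq_k^j$ and $\Div_\Vert v_k^j=R_k\phi_k^j$. Therefore
\[q_k^j-\bar a_ke_j-\Div_\Vert\sigma_k^j=(R_kq_k^j-\varphi_k*R_kq_k^j)-\np R_k\phi_k^j .\]
The family $r_k\nabla R_kq_k^j=\nabla v_k^j/r_k$ is admissible by the proof of (i). The first term on the right is its convolution, at scale $r_k$, with an integrable kernel of compact support, by the fundamental theorem of calculus. The same is true of $r_k\nabla\bar a_ke_j$. Moreover, $\nabla R_k\phi_k^j=(\nabla B)_k*(\phi_k^j/r_k)$. Lemma \ref{lem:seq} now gives the first two claims. The third follows by subtracting the first at the indices $k$ and $k-1$, because $q_k^j-q_{k-1}^j$ and $\Div_\Vert(\sigma_k^j-\sigma_{k-1}^j)$ are admissible by (i).

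(iii) The function $\varphi*B$ is a Schwartz function, and $q_k^j$ has bounded $L^2$ averages at scale $r_k$. This gives the first bound on all of $\mathcal U$. The second follows from Cauchy's estimate and the convexity of $\mathcal E$.

(iv) Write $\phi=\phi_k^d$ and $q=q_k^d$. Since $|e_d+\np\phi|\ge1$, we get from \eqref{eq:ell} and \eqref{eq:corr} that
\[q\cdot e_d=q\cdot(e_d+\np\phi)-\Div_\Vert(\phi q)+r_k^{-2}\phi^2\ge\lambda-\Div_\Vert(\phi q).\]
Convolution with $(\varphi*B)_k$ yields $(\bar a_k)_{dd}\ge\lambda-K_k*(|\phi/r_k||q|)$. We conclude by the Cauchy--Schwarz inequality, as $K_k*|q|^2\lesssim1$.
\end{proof}

\section{Carleson bounds for all slices at once}\label{sec:all}

The next lemma is the maximal form of the Kato estimate on which the paper rests.

\begin{lemma}\label{lem:ball}
Let $\delta_0:=\lambda/(32e\,d^2K_G)$. Let $a\in\mathcal E$, and let $u_1,u_2,\ldots\in X$ be real with $\sum_j|u_j(x)|^2\le\delta_0^2$ a.e. For every admissible $g$ there is $g^*\in\sC$ with $\Vert g^*\Vert_\sC\le2\sup_{\mathcal U}\Vert g\Vert_\sC$ such that
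\[\Big|g_k\Big[a+\sum_jz_ju_j\Big]\Big|\le g_k^*\quad\text{a.e.}\]
for all $k$ and all complex sequences $z$ with $\sum|z_j|^2\le1$.
\end{lemma}

\begin{proof}
Normalize $\sup_{\mathcal U}\Vert g\Vert_\sC=1$. For $\Vert y\Vert<\lambda/2$ we have $g[a+y]=\sum_{\nu\ge0}T_\nu(y,\dots,y)$ with symmetric $\nu$-linear maps $T_\nu:X^\nu\to\sC$. By Cauchy's estimate and the polarization formula,
\[\Vert T_\nu\Vert\le\frac{\nu^\nu}{\nu!}\Big(\frac2\lambda\Big)^\nu\le\Big(\frac{2e}\lambda\Big)^\nu .\]

First consider only sequences $z$ supported in $\{1,\dots,m\}$. We apply Proposition \ref{prop:groth} to each matrix entry of $(u_j(x)/\delta_0)_{j\le m}$, paired with $\operatorname{Re}z$ and with $\operatorname{Im}z$. This produces $y_i\in X$, independent of $z$, and numbers $\tau_i(z)$ such that
\[\sum_{j\le m}z_ju_j=\sum_i\tau_i(z)y_i,\qquad|\tau_i(z)|\le1,\qquad\sum_i\Vert y_i\Vert\le8d^2K_G\delta_0=\frac\lambda{4e}.\]
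Expanding each $T_\nu$ we obtain
\[\Big|g\Big[a+\sum_{j\le m}z_ju_j\Big]\Big|\le\sum_{\nu\ge0}\ \sum_{i_1,\dots,i_\nu}|T_\nu(y_{i_1},\dots,y_{i_\nu})| .\]
The right side does not depend on $z$, and its norm in $\sC$ is at most $\sum_\nu2^{-\nu}=2$.

Now let $g_k^*$ be the supremum of $|g_k[a+\sum z_ju_j]|$ over the countably many finitely supported $z$ in the unit ball whose entries have rational real and imaginary parts. Monotone convergence as $m\to\infty$ gives $\Vert g^*\Vert_\sC\le2$. The map $z\mapsto\sum z_ju_j$ is continuous from $\ell^2$ to $X$, so the inequality extends to every $z$ in the ball.
\end{proof}

We fix $\varepsilon_0:=\delta_0^2/512$. From here until the end of the proof of Theorem \ref{MAINTHM}, $A$ satisfies its hypotheses, and implicit constants may depend on $A$. After changing $b$ on a null set we have $A_t\in\mathcal E$ for all $t$. The map $t\mapsto A_t\in X$ is strongly measurable and $\Vert A_t-A_s\Vert_\infty\lesssim|b(t)-b(s)|$. In particular, functions like $g_k[A_t](x)$ have jointly measurable representatives, which we always use.

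\begin{prop}\label{prop:max}
For every admissible $g$ there is $g^*\in\sC$ such that, for all $k\in\mathbb Z$ and $s,t>0$,
\[|g_k[A_t]|\le g_k^*\qquad\text{and}\qquad|g_k[A_s]-g_k[A_t]|\le|b(s)-b(t)|\,g_k^*\qquad\text{a.e. on }\R^n.\]
\end{prop}

\begin{proof}
Choose $\rho>0$ with $\rho^2\sum_{j\le J}\Vert a_j\Vert_\infty^2\le\delta_0^2/2$. On complex $\ell^2$ we use the equivalent norm
\[\Vert z\Vert_*^2:=\rho^{-2}\sum_{j\le J}|z_j|^2+16^{-2}\sum_{j>J}|z_j|^2 .\]
The first $J$ coordinates of $b$ range in a bounded subset of $\R^J$, and $|b|\le1$. Hence there are finitely many $t_i$ such that every $t$ satisfies $\Vert b(t)-b(t_i)\Vert_*\le\frac14$ for some $i$. Apply Lemma \ref{lem:ball} with $a=A_{t_i}$, with $u_j=\rho a_j$ for $j\le J$ and $u_j=16a_j$ for $j>J$, and add the resulting majorants. We get $g^*\in\sC$ with
\[\Big|g\Big[A_t+\sum_jz_ja_j\Big]\Big|\le g^*\qquad\text{for all }t>0\text{ and }\Vert z\Vert_*\le\tfrac34 .\]
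This contains the first claim.

Let $\delta:=\Vert b(s)-b(t)\Vert_*$. If $\delta>\frac14$, then $|g[A_s]-g[A_t]|\le8\delta g^*$. If $0<\delta\le\frac14$, put $\gamma(w):=g[A_t+w(A_s-A_t)/\delta]$. By Cauchy's formula,
\[|\gamma(\delta)-\gamma(0)|=\Big|\frac1{2\pi i}\oint_{|w|=1/2}\frac{\delta\,\gamma(w)}{w(w-\delta)}dw\Big|\le4\delta g^* .\]
Multiplying $g^*$ by a constant finishes the proof.
\end{proof}

We call $g^*$ the \emph{majorant} of $g$. By Lemma \ref{lem:seq} (iii), $g_{k(t)}[A_t](x)\equiv0$ for every admissible $g$. Define
\[\bar A(x,t):=\bar a_{k(t)}[A_t](x).\]
Inserting the majorant of $\phi_k^d/r_k$ in Proposition \ref{prop:slice} (iv) and using Lemma \ref{lem:seq}, we also get
\begin{equation}\label{eq:pos}
(\lambda-\bar A_{dd})_+\equiv0 .
\end{equation}

\section{Approximate solutions of linear growth}\label{sec:approx}

If $A$ depends only on $t$, there are solutions $\xi\cdot x+\chi(t)$ with any prescribed constant vertical flux. We now construct analogues of them for our matrices. The first lemma assembles the potentials of the slices into a function on $\Omega$. Since $b$ need not be differentiable, we smooth the part at horizontal scale $r_l$ over a vertical distance $r_l$.

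\begin{lemma}\label{lem:glue}
Let $u$ be a potential. Let $\theta:\Omega\to\R$ be measurable with $|\theta|+t|\np\theta|\lesssim1$, and suppose that $\Vert\theta(\cdot,s)-\theta(\cdot,t)\Vert_\infty\lesssim|b(s)-b(t)|$ whenever $k(s)=k(t)$. Then there is $U=U(u,\theta)\in W^{1,2}_{loc}(\Omega)$, linear in $u$, such that
\[U/t\equiv0\qquad\text{and}\qquad\nabla U\equiv\theta\,\np u_{k(t)}[A_t].\]
\end{lemma}

\begin{proof}
Put $\psi_l:=u_l-u_{l-1}$, and let $g^*$ be the majorant of the admissible family $g_l:=(\psi_l/r_l,\nabla\psi_l)$. Take a Lipschitz function $\kappa$ with $\kappa=0$ on $[0,1]$ and $\kappa=1$ on $[2,\infty)$, and define
\[U:=\sum_lU_l,\qquad U_l(x,t):=\kappa(t/r_l)\fint_t^{t+r_l}\theta(x,s)\,\psi_l[A_s](x)\,ds .\]
For $t\in I_k$ only the indices $l=k-m$ with $m\ge0$ contribute, and $\kappa(t/r_l)=1$ if $m\ge1$.

With $k=k(t)$, $l=k-m$ and $0<\tau\le1$, let
\[D_{m,\tau}(x,t):=\big|\theta(x,t+\tau r_l)\,g_l[A_{t+\tau r_l}](x)-\theta(x,t)\,g_l[A_t](x)\big| .\]
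By Proposition \ref{prop:max} and the assumptions on $\theta$,
\[D_{m,\tau}(x,t)\lesssim\big(|b(t+\tau r_l)-b(t)|+1_{\{t+r_l\ge r_{k+1}\}}\big)g_l^*(x).\]
Hence $\Vert D_{m,\tau}\Vert_{\CM}\lesssim\mu_m+2^{-m/2}$ by Lemma \ref{lem:seq}. Differentiating $U_l$ we find
\begin{align*}
|U_l|/t&\lesssim2^{-m}g_l^*,\\
|\partial_tU_l|&\lesssim D_{m,1}+2^{-m}g_l^*,\\
|\np U_l-\theta\np\psi_l[A_t]|&\lesssim\int_0^1D_{m,\tau}\,d\tau+2^{-m}g_l^* .
\end{align*}
In the last two lines, $2^{-m}g_l^*$ accounts for the term with $\np\theta$ and, when $m=0$, for the cutoff $\kappa$. By \eqref{eq:dini}, the norms in $\CM$ of all the right hand sides are summable in $m$.

It remains to note that $\sum_{l_0<l\le k}\psi_l=u_k-u_{l_0}$. As $l_0\to-\infty$, the functions $u_{l_0}[A_t]$ tend to zero in $L^2_{loc}(\Omega)$. Their tangential gradients are bounded in $L^2_{loc}(\Omega)$, and therefore tend to zero weakly. So the partial sums of $\sum U_l$ converge weakly in $W^{1,2}_{loc}(\Omega)$, and the limit has the stated properties.
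\end{proof}

The second lemma integrates functions of $\bar A$ in $t$. Here we need control of every slice below height $t$ at the horizontal scale $t$, and the majorant provides it.

\begin{lemma}\label{lem:prim}
Let $\Psi$ be a Lipschitz function, with $m_-\le\Psi\le m_+$, on a ball of real matrices that contains all values of all $\bar a_k[A_s]$. There is a locally Lipschitz function $P=P(\Psi)$ on $\Omega$ with $m_-t\le P\le m_+t$ and $\nabla P\equiv\Psi(\bar A)e_d$.
\end{lemma}

\begin{proof}
Put $P_k(x,t):=\int_0^t\Psi(\bar a_k[A_s](x))\,ds$, and let
\[P:=(2-t/r_k)P_k+(t/r_k-1)P_{k+1}\qquad\text{for }t\in I_k .\]
This function is continuous across $t=r_k$ and has the stated size. Let $g^*$ be the majorant of $(r_k\nabla\bar a_k,\,r_k\nabla\bar a_{k+1},\,\bar a_{k+1}-\bar a_k)$. For $t\in I_k$ we have $\partial_tP_k=\Psi(\bar A)$ and
\[|\np P_k|+|\np P_{k+1}|+r_k^{-1}|P_{k+1}-P_k|+|\partial_t(P_{k+1}-P_k)|\lesssim g_k^* .\]
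Thus $|\nabla P-\Psi(\bar A)e_d|\lesssim g^*_{k(t)}$.
\end{proof}

\begin{prop}\label{prop:coord}
For $\xi\in\R^n$ and $\tau\in\R$ there are a function $\chi$ and an antisymmetric matrix field $\Sigma$, both in $W^{1,2}_{loc}(\Omega)$, such that $\chi/t,\nabla\chi,\Sigma/t,\nabla\Sigma\in\WB$ and
\begin{equation}\label{eq:coord}
A\big((\xi,0)+\nabla\chi\big)\equiv\tau e_d+\Div\Sigma .
\end{equation}
For $(\xi,\tau)=(0,1)$ we can in addition arrange that $\chi\approx t$.
\end{prop}\begin{proof}
For a real matrix $h$ set
\[\Theta(h):=\frac{\tau-\sum_{j\le n}h_{dj}\xi_j}{\max(h_{dd},\lambda)},\qquad\Psi_i(h):=e_i\cdot h\,(\xi,\Theta(h))\quad(i\le n).\]
These functions are Lipschitz on bounded sets. Let $\theta:=(\xi,\Theta(\bar A))$. By Proposition \ref{prop:slice} (iii), its components $\theta_j$ satisfy the assumptions of Lemma \ref{lem:glue}. By \eqref{eq:pos},
\[e_d\cdot\bar A\theta=\tau-(\lambda-\bar A_{dd})_+\Theta(\bar A)\equiv\tau .\]
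Let $\Sigma'$ be the antisymmetric matrix with $\Sigma'_{id}=-\Sigma'_{di}=P(\Psi_i)$ for $i\le n$ and all other entries zero. By Lemma \ref{lem:prim}, $\Div\Sigma'\equiv\sum_{i\le n}\Psi_i(\bar A)e_i$. Hence $\bar A\theta\equiv\tau e_d+\Div\Sigma'$. Define
\[\chi:=P(\Theta)+\sum_{j\le d}U(\phi^j,\theta_j),\qquad\Sigma:=\Sigma'+\sum_{j\le d}U(\sigma^j,\theta_j),\]
where $U$ acts on $\sigma^j$ entry by entry. The bounds in $\WB$ follow from the two lemmas and Definition \ref{def:adm}. Evaluating $\phi^j$, $q^j$ and $\sigma^j$ at $k=k(t)$ and $a=A_t$, we have
\[(\xi,0)+\nabla\chi\equiv\sum_j\theta_j(e_j+\np\phi^j).\]
By Propositions \ref{prop:slice} (ii) and \ref{prop:max}, it follows that
\[A\big((\xi,0)+\nabla\chi\big)\equiv\sum_j\theta_jq^j\equiv\bar A\theta+\sum_j\theta_j\Div_\Vert\sigma^j\equiv\tau e_d+\Div\Sigma .\]

Now let $(\xi,\tau)=(0,1)$. Then $2ct\le P(\Theta)\le t/(2c)$ for some $c\in(0,\frac12)$, and $\gamma:=(\chi-P(\Theta))/t\in\CM$. Put $w_1:=(ct-\chi)_+$ and $w_2:=(\chi-t/c)_+$. We have $w_i/t+1_{\{w_i>0\}}\lesssim|\gamma|$. By \eqref{eq:coord} there is $F\in\CM$ with $\Div(A\nabla\chi-F)=0$. Test this equation with $w_i\eta^2$, where $\eta$ is a standard cutoff that equals one on a Whitney cube $W$ and is supported in $W^*$. On $\{w_i>0\}$ the vector $\nabla\chi$ differs from $\pm\nabla w_i$ by a constant multiple of $e_d$. So the usual Caccioppoli computation gives
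\[\int_W|\nabla w_i|^2\lesssim\int_{W^*}|w_i/t|^2+1_{\{w_i>0\}}+|F|^2\lesssim\int_{W^*}\gamma^2+|F|^2 .\]
Thus $\nabla w_i\equiv0$. We may therefore replace $\chi$ by $\chi+w_1-w_2$, which lies between $ct$ and $t/c$.
\end{proof}

\section{Proof of Theorem \ref{MAINTHM}}\label{sec:main}

\subsection{The Dirichlet problem}

Let $G\approx t$ be the function given by Proposition \ref{prop:coord} for $(\xi,\tau)=(0,1)$. Then $A\nabla G=H+F$, where $\nabla G,H\in\WB$, $\Div H=0$ and $F\in\CM$.

\begin{lemma}\label{lem:energy}
Let $Z$ be a bounded vector field with compact support in $\Omega$, and let $v\in W^{1,2}_{loc}\cap L^\infty$ solve $L^*v=\Div Z$. Then, for every cube $Q$,
\[\int_{T(Q)}|\nabla v|^2t\lesssim\int_{CQ}N(v)^2+\int_{T(2Q)}|Z|^2t+|Z||v|(1+|\nabla G|).\]
\end{lemma}

\begin{proof}
Let $\eta$ be a cutoff that equals one on $Q\times(2\epsilon,\ell(Q))$, is supported in $2Q\times(\epsilon,2\ell(Q))$, and satisfies $|\nabla\eta|\lesssim\ell(Q)^{-1}+\epsilon^{-1}1_{\{\epsilon<t<2\epsilon\}}$. Testing the equation with $vG\eta^2$ gives
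\[\int A^T\nabla v\cdot\nabla v\,G\eta^2=-\int v\eta^2\nabla v\cdot(H+F)-2\int vG\eta\,A^T\nabla v\cdot\nabla\eta+\int Z\cdot\nabla(vG\eta^2).\]
Since $H$ is divergence free, $-\int v\eta^2\nabla v\cdot H=\int v^2\eta\nabla\eta\cdot H$. We use Young's inequality, together with $G\approx t$ and $t|\nabla\eta|\lesssim1$, and hide the terms containing $\nabla v$. This leaves
\[\int|\nabla v|^2t\eta^2\lesssim\int_{T(2Q)}v^2\Big(\frac{|F|^2}t+(1+|H|)|\nabla\eta|\Big)+\int_{T(2Q)}|Z|^2t+|Z||v|(1+|\nabla G|).\]
As $F\in\CM$ and $H\in\WB$, the factor multiplying $v^2$ is the density of a Carleson measure, uniformly in $\epsilon$ and $Q$. Apply the second inequality in \eqref{eq:tent} and let $\epsilon\to0$.
\end{proof}

With $Z=0$, the lemma and Proposition \ref{prop:cme} show that the elliptic measure of $L^*$ is in $A_\infty$. We fix $p\in(1,2)$ such that $(D)_{p'}$ holds for $L^*$; every $p$ close enough to $1$ will do. The hypotheses of the theorem are invariant under transposition, so it only remains to prove $(R)_p$ for $L$.

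\subsection{The regularity problem}

By mollification, the maximum principle and Fatou's lemma we may assume that $f\in C_c^\infty(\R^n)$. Let $u$ be the solution with datum $f$.
\medskip

\emph{Step 1: an extension of $f$.} For $j\le n$, Proposition \ref{prop:coord} with $\tau=0$ gives $\chi_j$, $\Sigma_j$ and $F_j\in\CM$ with $A(e_j+\nabla\chi_j)=\Div\Sigma_j+F_j$. Let $\tilde f(\cdot,t):=t^{-n}\varphi(\cdot/t)*f$ and
\[V:=\tilde f+\sum_{j\le n}\chi_j\partial_j\tilde f,\qquad E:=|\partial_t\tilde f|+t|\nabla\np\tilde f| .\]
The product rule gives
\begin{equation}\label{eq:V}
A\nabla V=\Div\Big(\sum_j\Sigma_j\partial_j\tilde f\Big)+\mathcal F,\qquad|\mathcal F|\lesssim|\np\tilde f|\sum_j|F_j|+YE,
\end{equation}
where $Y:=1+\sum_j(|\chi_j|+|\Sigma_j|)/t\in\WB$. Each derivative appearing in $E$ is a convolution of $\nabla f$, at scale $t$, with a kernel in $C_c^\infty$ of mean zero. Hence $N(\np\tilde f)+N(E)\lesssim M(\nabla f)$, and so
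\begin{equation}\label{eq:NV}
\fint_W|\nabla V|\lesssim\inf_{Q_W}M(\nabla f).
\end{equation}
Furthermore, $\fint_W|YE|^2\lesssim\sup_WE^2$. By Sobolev's inequality on $W$, this supremum is at most a finite sum of averages over $W$ of squares of convolutions of the same type. The classical Littlewood--Paley inequality therefore gives
\begin{equation}\label{eq:AV}
\Vert\mathcal A(YE)\Vert_p\lesssim\Vert\nabla f\Vert_p .
\end{equation}
Finally, $|\nabla\tilde f|+E\le C_f(1+t)^{-n-1}$, and these functions vanish for $|x|>C_f(1+t)$. Thus all terms in \eqref{eq:V} belong to $L^2(\Omega)$, and $V-\tilde f\in\dot W_0^{1,2}$. In particular $u-V\in\dot W_0^{1,2}$.
\medskip

\emph{Step 2: a dualizing vector field.} Fix a finite family of Whitney cubes $W$, and let $N_0(x):=\max_W1_{Q_W}(x)\fint_W|\nabla u|$. Choose $g\ge0$ with $\Vert g\Vert_{p'}=1$ and $\Vert N_0\Vert_p=\int N_0g$. Choose disjoint sets $E_W\subset Q_W$ with $N_0=\sum_W1_{E_W}\fint_W|\nabla u|$, and put
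\[c_W:=\frac1{|Q_W|}\int_{E_W}g,\qquad Z_W:=\frac{c_W}{\ell(Q_W)}\frac{\nabla u}{|\nabla u|}1_W,\qquad Z:=\sum_WZ_W,\qquad\beta:=\sum_Wc_W1_{2Q_W},\]
with $Z_W=0$ where $\nabla u=0$. Then $\Vert N_0\Vert_p=\int Z\cdot\nabla u$. For every $\psi\ge0$ we have $\int\beta\psi\lesssim\int g\,M\psi$, whence $\Vert\beta\Vert_{p'}\lesssim1$.

Let $v_W\in\dot W_0^{1,2}$ solve $L^*v_W=\Div Z_W$, and let $v:=\sum_Wv_W$. We claim that
\begin{equation}\label{eq:v}
\Vert\mathcal C(t\nabla v)\Vert_{p'}\lesssim1 .
\end{equation}
The energy estimate and Hardy's inequality give $\fint_{W^*}v_W^2\lesssim c_W^2$. By Moser's estimate, $|v_W|\lesssim c_W$ on $W$. Let $u_W$ solve $L^*u_W=0$ with a smooth datum between $1_{Q_W}$ and $1_{2Q_W}$. Then $u_W\ge0$, and $u_W\gtrsim1$ on $W$. For large $C$ the functions $(\pm v_W-Cc_Wu_W)_+$ lie in $\dot W_0^{1,2}$ and vanish on $W$. Using them as test functions shows that they vanish identically. Thus $|v|\lesssim\sum_Wc_Wu_W$, and $(D)_{p'}$ for $L^*$ gives
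\[\Vert N(v)\Vert_{p'}\lesssim\Vert\beta\Vert_{p'}\lesssim1.\]
Since $\nabla G\in\WB$, we also have
\[\int_{T(2Q)}|Z|^2t+|Z||v|(1+|\nabla G|)\lesssim\sum_{W\cap T(2Q)\ne\emptyset}|Q_W|\big(c_W^2+c_W\sup_W|v|\big)\lesssim\int_{CQ}\beta^2+\beta N(v).\]
By Lemma \ref{lem:energy} we get $\mathcal C(t\nabla v)^2\lesssim M(N(v)^2+\beta^2)$. This proves \eqref{eq:v}, because $p'>2$.
\medskip

\emph{Step 3: conclusion.} We use first the equation for $v$, and then the equation for $u$ and \eqref{eq:V}. The first term on the right of \eqref{eq:V} is divergence free, so
\[\int Z\cdot\nabla(u-V)=\int A\nabla(u-V)\cdot\nabla v=-\int\mathcal F\cdot\nabla v .\]
By the Cauchy--Schwarz inequality, $\sup_{Q\ni x}|Q|^{-1}\int_{T(Q)}|F_j||\nabla v|\lesssim\mathcal C(t\nabla v)(x)$. Hence \eqref{eq:tent} and \eqref{eq:V}--\eqref{eq:v} yield
\begin{align*}
\Vert N_0\Vert_p&\le\int_\Omega|Z||\nabla V|+\int_\Omega|\mathcal F||\nabla v|\\
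&\lesssim\int_{\R^n}\beta\,M(\nabla f)+\int_{\R^n}\big(M(\nabla f)+\mathcal A(YE)\big)\,\mathcal C(t\nabla v)\lesssim\Vert\nabla f\Vert_p .
\end{align*}
By monotone convergence, the same bound holds when $N_0$ is formed with all Whitney cubes. Since $u$ is a solution, the inequalities of Caccioppoli, Moser and Poincar\'e bound the $L^2$ average of $\nabla u$ over $B((y,t),t/2)$ by its $L^1$ average over $B((y,t),3t/4)$. The latter ball is covered by boundedly many Whitney cubes of size comparable to $t$. Therefore
\[\{\tilde N(\nabla u)>Cs\}\subset\{M1_{\{N_0>s\}}>1/C\}\qquad\text{for all }s>0,\]
and $\Vert\tilde N(\nabla u)\Vert_p\lesssim\Vert N_0\Vert_p\lesssim\Vert\nabla f\Vert_p$. Theorem \ref{MAINTHM} is proved. \qed

\subsection{Proof of Corollary \ref{cor:width}}

For $m\ge0$ let $E_m$ be a space of dimension at most $2^m$ whose distance from every slice is at most $C2^{-m\alpha}$. By the bound on the variation, each $I_k$ splits into at most $C2^{m\alpha}$ intervals, possibly degenerate, on each of which $A_t$ oscillates by at most $2^{-m\alpha}$. Choosing one element of $E_m$ for each interval, we get a step function $t\mapsto A^m_t\in E_m$ with $\Vert A^m_t-A_t\Vert_\infty\lesssim2^{-m\alpha}$. With $A^{-1}:=0$ we have $A=\sum_{m\ge0}(A^m-A^{m-1})$.

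Consider one matrix entry of $A^m_t-A^{m-1}_t$. It has norm at most $C2^{-m\alpha}$ and lies in a fixed subspace of $L^\infty(\R^n)$ of dimension at most $2^{m+1}$. By John's theorem this subspace has a Euclidean norm with $\Vert h\Vert_\infty\le|h|\le2^{(m+1)/2}\Vert h\Vert_\infty$. An orthonormal basis $(h_i)$ for this norm satisfies $\sum_ih_i(x)^2\le1$ a.e. Expanding in the basis and rescaling, we can write the entry as a scalar product $u_m(x)\cdot v_m(t)$ with
\[|u_m(x)|+|v_m(t)|\lesssim2^{-m\epsilon},\qquad2\epsilon:=\alpha-\tfrac12>0 .\]
Here $v_m$ is a step function with at most $C2^{m\alpha}$ steps in each $I_k$.

List the components of all the $u_m$, multiplied by the corresponding matrix units, as $(a_j)$, and list those of the $v_m$ as $(b_j)$. The series $\sum|a_j|^2$ and $\sum|b_j|^2$ converge uniformly, so \eqref{eq:sep} holds after moving a constant from $b$ to $a$. Counting the jumps gives
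\[\mu_l^2\lesssim\sum_{m\ge0}2^{-2m\epsilon}\min(1,2^{m\alpha-l})\lesssim2^{-2\epsilon l/\alpha}.\]
So \eqref{eq:dini} holds, and Theorem \ref{MAINTHM} applies. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

Let $n=1$, and let $\omega$ and $\mathcal G$ be the elliptic measure and the Green function with pole at $(0,10)$. For a dyadic interval $Q\subset[0,1)$ with center $x_Q$ we have (cf. \cite{CFMS81})
\begin{equation}\label{eq:cfms}
\sup_{T(2Q)}\mathcal G\approx\mathcal G(x_Q,|Q|)\approx\omega(Q).
\end{equation}
Let $Q^-$ and $Q^+$ be the left and right halves of $Q$. For a measure $\nu$ put $\Delta_\nu(Q):=|\nu(Q^-)-\nu(Q^+)|/\nu(Q)$. If $\nu$ has an $A_\infty$ density $w$ on $[0,1)$, then
\begin{equation}\label{eq:buckley}
\sum_{Q\subset Q_0}|Q|\,\Delta_\nu(Q)^2\le C|Q_0|\qquad\text{for all dyadic }Q_0\subset[0,1).
\end{equation}
This is well known (cf. \cite{FKP91}). Indeed, $\Delta_\nu(Q)^2\le2\log\fint_Qw-\log\fint_{Q^-}w-\log\fint_{Q^+}w$. By telescoping and Jensen's inequality, the sum is at most $2|Q_0|(\log\fint_{Q_0}w-\fint_{Q_0}\log w)$.

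\subsection{The bound on $t\partial_tA$ cannot be relaxed}

We use basic facts about $H$-convergence of uniformly elliptic matrices (cf. \cite[Chapter 1]{All02}). It is local and metrizable, and it follows from a.e. convergence. If $A_m$ $H$-converges to $A$, and solutions $v_m$ for $A_m$ converge to $v$ weakly in $W^{1,2}_{loc}$, then $A_m\nabla v_m\rightharpoonup A\nabla v$. Let $s(y):=\operatorname{sgn}\sin(2\pi y)$. By the lamination formula, as $\Lambda\to\infty$,
\begin{equation}\label{eq:lam}
\big(1\pm\tfrac12s(\Lambda x)\big)I\xrightarrow{H}\operatorname{diag}(\tfrac34,1),\qquad\big(1\pm\tfrac12s(\Lambda t)\big)I\xrightarrow{H}\operatorname{diag}(1,\tfrac34).
\end{equation}
On $R:=(-1,1)\times(0,2)$ we define a model matrix by
\[A_\sharp:=\begin{cases}I&\text{if }t<1,\\ \operatorname{diag}(1,\frac34)&\text{if }t>1,\ x<0,\\ \operatorname{diag}(\frac34,1)&\text{if }t>1,\ x>0.\end{cases}\]
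For a dyadic interval $Q$ we write $A^Q(x,t):=A(x_Q+|Q|x/2,\,|Q|t/2)$. We will make $A^Q$ close to $A_\sharp$ for too many intervals $Q$.
\medskip

\emph{One block.} Fix $m\ge2$. List the words $w$ in the letters $0,1$ of length $|w|<m$, shorter words first. Assign to them powers of two $\rho_w\le\frac14$, each at most $1/(2m)$ times the preceding one. Put $E_\emptyset:=[0,1)$. Given $E_w$ with $|w|<m$, split it into dyadic intervals of length $2\rho_w$, which we call \emph{marked}. Let $E_{w0}$ be the union of their left halves, and $E_{w1}$ the union of their right halves. The marked intervals are distinct, and their total length is $m$.

With frequencies $\Lambda_w$ still to be chosen, define
\[a(x):=s(\Lambda_wx)\ \text{ on }E_w\text{ if }|w|=m,\qquad b(t):=\tfrac12s(\Lambda_wt)\ \text{ on }(\rho_w,2\rho_w)\text{ if }|w|<m,\]
and let $b=0$ elsewhere. Order the words of length at most $m$ so that each $w$ comes after all words beginning with $w1$ and before all words beginning with $w0$. This ordering is familiar from divergent rearrangements of Haar series (cf. \cite{Ole75}). Let the frequencies tend to infinity one at a time, in this order.

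Let $Q$ be a marked interval for $w$. On $Q^+\times(\rho_w,2\rho_w)$ the horizontal frequencies go to infinity before $\Lambda_w$, and on $Q^-\times(\rho_w,2\rho_w)$ they do so after $\Lambda_w$. By \eqref{eq:lam} and locality, for $A=(1+ab)I$ the iterated $H$-limit of $A^Q$ on $R^+:=(-1,1)\times(1,2)$ is $A_\sharp$. So we can fix finite frequencies such that, for every marked $Q$, the distance from $A^Q$ to $A_\sharp$ is less than $1/m$ in a fixed metric for $H$-convergence on $R^+$. This remains true if we replace $b$ by a smooth function that is close to it in $L^1$, bounded by $\frac12$, and supported in the same layers. Also, $A^Q=I$ for $1/m<t<1$.
\medskip

\emph{All blocks.} Dilate the $m$-th block in both variables by a small power of two $\epsilon_m$, and translate it so that its base is a dyadic interval in $[2^{-m},2^{1-m})$. Let $a$ be given by the blocks on their bases, and let $a=1$ elsewhere. Let $b$ be the sum of the dilated functions. The quantity $\sup t|b'(t)|$ of a single block is finite and invariant under dilation. Hence, if $\epsilon_m\to0$ fast enough, the supports of the summands are disjoint, $t|b'(t)|\le\eta(t)$, and the two properties of $A^Q$ above persist.
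\medskip

\emph{The contradiction.} Suppose that $\omega\in A_\infty$. Summing over the marked intervals $Q'$ of the $m$-th block, we get from \eqref{eq:buckley} that
\[\sum_{Q'}|Q'|\sum_{Q\subset Q'}\frac{|Q|^2}{|Q'|^2}\Delta_\omega(Q)^2\le2C\epsilon_m,\qquad\text{while}\qquad\sum_{Q'}|Q'|=m\epsilon_m .\]
So the inner sum is at most $2C/m$ for some marked interval $Q_m$. Rescale $\omega|_{Q_m}$ to a measure $\omega_m$ of mass $2$ on $(-1,1)$. Then $\omega_m$ converges weakly to Lebesgue measure. The functions
\[v_m(x,t):=\frac{2\,\mathcal G(x_{Q_m}+|Q_m|x/2,\,|Q_m|t/2)}{\omega(Q_m)}\]
vanish for $t=0$ and are uniformly bounded on $R$ by \eqref{eq:cfms}. They satisfy
\[\int_RA^{Q_m}\nabla v_m\cdot\nabla\psi=-\int\psi(x,0)\,d\omega_m(x)\qquad\text{for }\psi\in C_c^\infty((-1,1)\times(-2,2)).\]
By Caccioppoli's inequality, a subsequence converges weakly in $W^{1,2}$ on compact subsets of $(-1,1)\times[0,2)$. The limit $v$ vanishes for $t=0$, and $\int_RA_\sharp\nabla v\cdot\nabla\psi=-\int\psi(x,0)\,dx$.

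Consequently $v-t$, extended by zero to $t<0$, is harmonic for $t<1$. So $v=t$ for $0<t<1$. We repeat this argument across $t=1$, separately for $x<0$ and $x>0$, where the coefficients are constant. It gives $v=t$ on the upper right square and $v=1+\frac43(t-1)$ on the upper left square. Then $v$ jumps across $x=0$, which is impossible for a function in $W^{1,2}_{loc}$. This proves (i).

\subsection{The exponent $1/2$ is not admissible}

Fix $\psi\in C_c^\infty((-\frac12,\frac12))$ with $\psi(0)=1$. Let $C_0:=8\Vert\psi''\Vert_\infty$, and let $\Lambda\ge8+4C_0$ be a power of two. Put $\rho_j:=\Lambda^{-j}$ and $\delta_j:=\epsilon j^{-1/2}$ with $\epsilon$ small. Define $f_0:=1$ and
\[f_j:=f_{j-1}+g_j',\qquad g_j(x):=\delta_j\rho_j\sum_{Q\text{ dyadic},\ |Q|=\rho_j}f_{j-1}(x_Q)\,\psi\Big(\frac{x-x_Q}{\rho_j}\Big).\]
We claim that $f_j>0$ and $|f_j'|\le C_0\delta_jf_j/\rho_j$. If this holds for $j-1$, then $f_{j-1}$ varies by a factor of at most $2$ on intervals of length $\rho_j$. Hence $|g_j'|\le2\delta_j\Vert\psi'\Vert_\infty f_{j-1}\le f_{j-1}/2$, and
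\[|f_j'|\le\Big(\frac{2C_0}\Lambda+\frac{C_0}4\Big)\frac{\delta_jf_{j-1}}{\rho_j}\le\frac{C_0\delta_jf_j}{\rho_j},\]
which proves the claim.

Let $\kappa$ be smooth with $0\le\kappa\le1$, $\kappa=1$ on $[0,1]$ and $\kappa=0$ on $[2,\infty)$. Set
\[K:=1+\sum_j\kappa(t/\rho_j)g_j'(x),\qquad G:=tK,\qquad H:=\Big(-\sum_j\rho_j^{-1}\kappa'(t/\rho_j)g_j(x),\ K\Big).\]
Then $\Div H=0$. With $Z:=\nabla G$ and $D:=H-Z$, the symmetric matrix
\[A:=I+\frac{D\otimes Z+Z\otimes D}{|Z|^2}-\frac{(D\cdot Z)\,Z\otimes Z}{|Z|^4}\]
satisfies $A\nabla G=H$, and $A=I$ for $t\ge2\rho_1$. For $2\rho_{j+1}\le t\le2\rho_j$ we have $K=f_{j-1}+\kappa(t/\rho_j)g_j'\approx f_j$, and the bounds above give
\[|Z-Ke_2|+|D|+t|\partial_tZ|+t|\partial_tD|\lesssim\delta_jK .\]
Thus $|A-I|+t|\partial_tA|\lesssim\delta_j$ in this range of $t$, and $A$ is elliptic if $\epsilon$ is small. The part of the curve $t\mapsto A_t$ with $t\ge2\rho_{k+1}$ has length $O(k^{1/2})$, and the rest of it lies within $O(k^{-1/2})$ of $I$. So the curve is covered by $k$ balls of radius $O(k^{-1/2})$, and $w_k(A)=O(k^{-1/2})$.

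For a dyadic interval $Q\subset[0,1)$ with $\rho_{j+1}\le|Q|\le\rho_j$, the integral $\int_Qf_i$ does not depend on $i\ge j$. We call it $\nu(Q)$. This set function is additive, and $\nu(Q)\approx|Q|f_j(x_Q)\approx G(x_Q,|Q|)$. The function $G$ is a positive solution that vanishes continuously on the boundary. Hence the boundary Harnack principle and \eqref{eq:cfms} give $\nu(Q)\approx\omega(Q)$. If $\omega\in A_\infty$, then $\nu$ extends to a measure with an $A_\infty$ density and satisfies \eqref{eq:buckley}. But for $|Q|=\rho_j$,
\[\nu(Q^-)-\nu(Q^+)\ge2g_j(x_Q)-\rho_j^2\sup_Q|f_{j-1}'|\ge\Big(2-\frac{4C_0}\Lambda\Big)\delta_j\rho_jf_{j-1}(x_Q)\ge\frac{\delta_j}2\,\nu(Q).\]
Since $\sum\delta_j^2=\infty$, this contradicts \eqref{eq:buckley} and proves (ii). \qed

\end{document}
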